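# On the best constant in the non-commutative lacunary maximal inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Nagel–Stein–Wainger maximal inequality for operator-valued functions, for all $1<p<\infty$, in every dimension and for lacunary sets of any finite order. For the directions $(1,2^{-j})$ the best constant is $\exp\big((p-1)^{-1+o(1)}\big)$ as $p\to1$, whereas the commutative constant grows polynomially. Differentiation in these directions fails in every class $L\log^kL$, and its threshold is $L\exp\big((\log L)^{1/2+o(1)}\big)$.

## 1. Introduction

Junge and Xu [JX1] compared the best constants in the non-commutative martingale inequalities with their classical counterparts. Each constant has either the commutative order or its square, and the loss comes from the triangular projection. Many geometric maximal inequalities have since been extended to operator-valued functions; see [M], [L], [HWW] and, recently, [HLRW], [LL]. It is natural to ask whether the price of such an extension is always a power of the classical constant. We show that for differentiation in lacunary directions the extension exists, but its price is exponential.

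Let $\mathcal M$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$. Equip $\mathcal N=L^\infty(\mathbb R^d)\bar\otimes\mathcal M$ with the trace $\nu=\int\otimes\,\tau$. For $v\in\mathbb R^d$ put
$$A_vf(x)=\frac12\int_{-1}^1f(x-sv)\,ds .$$
A *set of directions* is a subset $\Omega\subset\mathbb R^d\setminus\{0\}$ stable under multiplication by non-zero reals. Thus segments of all lengths are allowed.

For $1<p<\infty$, let $\Lambda_p(\Omega)\le\infty$ be the least constant such that, for every $\mathcal M$ and every positive $f\in L^p(\mathcal N)$, there is $g$ with
$$\|g\|_p\le\Lambda_p(\Omega)\|f\|_p\qquad\text{and}\qquad A_vf\le g,\quad\forall\,v\in\Omega .$$
By weak compactness it suffices to majorize finite subfamilies. We write $p'=p/(p-1)$. The letters $c,C$ denote positive constants, which depend at most on $d$ unless otherwise stated.

A single direction is covered by Mei [M], and also by the maximal ergodic theorem of [JX2].

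**Theorem 1 (Non-commutative Hardy–Littlewood inequality).** *If $\Omega$ lies in a line, then $\Lambda_p(\Omega)\le Cp'^2$.*

To describe lacunary sets, fix a basis in which no vector of $\Omega$ has a zero coordinate. The *sectors* of $\Omega$ are the sets
$$\Omega_{\sigma,n}=\{v\in\Omega:\ 2^n\le|v_k/v_l|<2^{n+1}\},\qquad\sigma=(k,l),\ k<l,\quad n\in\mathbb Z .$$
A set of directions has *depth* $0$ if it lies in a line. It has depth at most $D+1$ if one of the following holds:

- it is a union of two sets of depth at most $D$;
- its span has dimension at least two and has a basis as above in which every sector has depth at most $D$.

The basic example of finite depth is
$$\Omega_\lambda=\{r(1,\lambda^j):\ r\ne0,\ j\ge1\}\subset\mathbb R^2,\qquad0<\lambda<1 .$$
Other examples are the iterated lacunary sets of [SS] and Carbery's directions $(2^{n_1},\dots,2^{n_d})$.

**Theorem 2 (The commutative case).** *If $\mathcal M=\mathbb C$ and $\Omega$ has finite depth, the maximal inequality holds for all $1<p<\infty$. For $\Omega_\lambda$ its constant is $O(p'^{\,C})$ as $p\to1$.*

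This is due to Nagel, Stein and Wainger [NSW] for $\Omega_\lambda$. It was extended in [SS], [C], [A] and, in the present generality, by Parcet and Rogers [PR1]. See [B] for the converse in the plane. The polynomial growth follows from the classical proof, as we recall after Lemma 8. By extrapolation, the averages along $\Omega_\lambda$ differentiate $L\log^kL$ for some $k$.

Here is our main result.

**Theorem 3.** *Let $1<p\le2$.*

(i) *If $\Omega\subset\mathbb R^d$ has depth at most $D$, then*
$$\Lambda_p(\Omega)\le\exp\big(C(D+1)\,p'\log p'\big).$$

(ii) *For every $0<\lambda<1$,*
$$\Lambda_p(\Omega_\lambda)\ge c\,p'^{-3/2}\,2^{p'/4}.$$
*This lower bound is already obtained with matrix-valued functions.*

Interpolation with $p=\infty$ (see [JX2]) shows that $\Lambda_p(\Omega)$ is also finite for $p>2$.

The exponential growth changes the convergence theorem. Let $Q=[0,1]^d$, $\tau(1)=1$ and $\mathcal N_Q=L^\infty(Q)\bar\otimes\mathcal M$. We say that $A_vf\to f$ *bilaterally almost uniformly* on $Q$ if for every $\varepsilon>0$ there is a projection $e\in\mathcal N_Q$ such that $\nu(1_Q-e)\le\varepsilon$ and $\|e(A_vf-f)e\|_\infty\to0$ as $v\to0$ in $\Omega$. Set
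$$\Phi_a(t)=t\exp\big(a\sqrt{\log(3+t)}\big),\qquad\Psi_a(t)=t\exp\big(a\sqrt{\log(3+t)\log\log(3+t)}\big).$$

**Theorem 4.** (i) *If $\Omega$ has finite depth, there is $a=a(\Omega)$ with the following property. Whenever $\tau(1)=1$, $f\ge0$ and $\nu(\Psi_a(f))<\infty$, we have $A_vf\to f$ bilaterally almost uniformly on $Q$.*

(ii) *Let $\mathcal M$ be the hyperfinite $\mathrm{II}_1$ factor, $d=2$ and $0<\lambda<1$. There is a compactly supported $f\ge0$, with $\nu(\Phi_a(f))<\infty$ for all $0<a<\sqrt{\log2}$, such that*
$$\limsup_{v\to0,\ v\in\Omega_\lambda}\|e(A_vf)e\|_\infty=\infty$$
*for every non-zero projection $e\in\mathcal N_Q$. In particular, $f$ lies in all the classes $L\log^kL$.*

The upper and lower bounds do not match completely. A factor $\log p'$ remains in the exponent in Theorem 3, and it produces the iterated logarithm in Theorem 4.

The closest non-commutative results that we know are Lai's $L^2$ estimate for the Kakeya maximal function [L], the work of Parcet and Rogers on lacunary Hilbert transforms [PR2], and the bootstrap arguments of Hong, Wang and Wang [HWW], which use row and column square functions.

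The case $p\ge2$ of our inequality needs only Theorem 1 and Plancherel's theorem. For $p<2$ the classical proof uses the unconditionality of the decomposition into lacunary sectors, and this is false for matrices. Indeed, attach the frequency $(R^k,R^l)$, with $R$ large, to the entry $(k,l)$. The sectors then become the diagonals of the matrix, which are not unconditional in the Schatten class $S^p$ for $p\ne2$.

We keep the geometric decomposition of [NSW], [PR1] and the self-improving scheme of [C], [PR1], where it is credited to Christ. We replace the square function by a Hausdorff–Young inequality in the index of the sector. The lower bound comes from a finite planar set with many points on lines of lacunary slopes. Its size is governed by the growth rate $\exp(c\sqrt{\log N})$ familiar from the Konyagin–Łaba example for sums of dilates [KL].

Section 2 contains the Hausdorff–Young inequality. Theorem 3 is proved in Section 3, and Theorem 4 in Section 4.

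## 2. Maximal norms and Fourier coefficients

For a finite family $(x_n)$ in $L^p(\mathcal N)$, the maximal norm of [P], [J] is
$$\|{\sup_n}^+x_n\|_p=\inf\big\{\|a\|_{2p}\,\sup_n\|y_n\|_\infty\,\|b\|_{2p}:\ x_n=ay_nb\big\}.$$
This is a norm, invariant under taking adjoints. For selfadjoint families it equals the infimum of $\|g\|_p$ over all $g$ with $-g\le x_n\le g$ for every $n$; see [JX2], [HWW].

Let $V$ be finite, and let $T_v$, $v\in V$, be convolutions with finite positive measures $\mu_v$. For $W\subset V$, denote by $\mathfrak m(W)$ the least constant such that
$$\|{\sup_{v\in W}}^+T_vf\|_p\le\mathfrak m(W)\|f\|_p,\qquad f\ge0 .$$

**Lemma 5.** (i) *If $T'_v$ is the convolution with a real measure $\mu'_v$ and $|\mu'_v|\le\mu_v$, then*
$$\|{\sup_v}^+T'_vx_v\|_p\le2\,\mathfrak m(V)\,\|{\sup_v}^+x_v\|_p .$$

(ii) *Let $V$ be partitioned into sets $V_n$, and write $n(v)=n$ for $v\in V_n$. Then*
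$$\|{\sup_v}^+T_vx_{n(v)}\|_p\le2\max_n\mathfrak m(V_n)\Big(\sum_n\|x_n\|_p^p\Big)^{1/p}.$$

*Proof.* It is enough to obtain the constant $1$ in place of $2$ for selfadjoint families. If $\pm x_v\le h$, then $\pm T'_vx_v\le T_vh$, which gives (i).

For (ii), let $g_n$ majorize $T_v|x_n|$ for $v\in V_n$. Since $t^{1/p}$ is operator monotone,
$$\pm T_vx_{n(v)}\le g_{n(v)}\le\Big(\sum_ng_n^p\Big)^{1/p}.$$
The last operator has norm $(\sum_n\|g_n\|_p^p)^{1/p}$. ∎

The next lemma can be deduced from the interpolation theory of the spaces $L^p(\mathcal N;\ell_r)$ in [P], [JP]. We give a direct proof. The torus carries its probability measure.

**Lemma 6.** *Let $1<p\le2$, and let $I\subset\mathbb Z^m$ be finite. Let $T$ be a linear map from $L^p(\mathcal N)^I$ to a Banach space, such that*
$$\|Tx\|\le\mathfrak a\,\|{\sup_n}^+x_n\|_p\qquad\text{and}\qquad\|Tx\|\le\mathfrak b\Big(\sum_n\|x_n\|_p^p\Big)^{1/p}.$$
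*Then for every $F\in L^p(\mathbb T^m;L^p(\mathcal N))$,*
$$\big\|T\big((\widehat F(n))_{n\in I}\big)\big\|\le\mathfrak a^{2-p}\,\mathfrak b^{p-1}\|F\|_p .$$

*Proof.* By density and homogeneity, assume that $\|F\|_p=1$ and that $F$ is a simple function with values in $e\mathcal Ne$, where $\nu(e)<\infty$. We may also assume that each $|F(\theta)|$ has finite spectrum. Complex powers of positive operators are taken on their supports. Write $F=u|F|$ and, for $\varepsilon>0$, put
$$\alpha=\int|F^*|^p+\varepsilon e,\qquad\beta=\int|F|^p+\varepsilon e .$$
For $0\le\operatorname{Re}z\le1$ define
$$Y_n(z)=\alpha^{(z-1)/2}\Big(\int\mathrm e^{-in\cdot\theta}\,u|F|^{p(1-z/2)}\,d\theta\Big)\beta^{(z-1)/2}.$$
When $\operatorname{Re}z=0$, the integrand has the form $|F^*|^{p/2}\,y(\theta)\,|F|^{p/2}$ with $\|y(\theta)\|_\infty\le1$. The Cauchy–Schwarz inequality then gives $\|Y_n(z)\|_\infty\le1$. When $\operatorname{Re}z=1$, Bessel's inequality gives $\sum_n\|Y_n(z)\|_2^2\le1$.

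By the usual interpolation of $L^p$-spaces, the operators $Y_n=Y_n(2/p')$ satisfy
$$\sum_n\|Y_n\|_{p'}^{p'}\le1,\qquad\widehat F(n)=\alpha^{(2-p)/(2p)}\,Y_n\,\beta^{(2-p)/(2p)}.$$

Now write $Y_n=u_n|Y_n|$ and consider a second family,
$$X_n(z)=\alpha^{(1-z)/(2p)}\,u_n|Y_n|^{z/(p-1)}\,\beta^{(1-z)/(2p)}.$$
As an $L^p$-valued function it is bounded and continuous on the strip, and analytic inside. We have $X_n(p-1)=\widehat F(n)$. On the two boundary lines,
$$\|{\sup_n}^+X_n(it)\|_p\le(1+\varepsilon\nu(e))^{1/p},\qquad\sum_n\|X_n(1+it)\|_p^p=\sum_n\|Y_n\|_{p'}^{p'}\le1 .$$
Apply the three lines theorem to $TX(z)$ and let $\varepsilon\to0$. ∎

## 3. Proof of Theorem 3

We begin with the upper bound. Let $d\ge2$ and $1<p\le2$. Fix $\psi\in C_c^\infty(\mathbb R)$ with $\psi(s)=1$ for $|s|\le\log_2(4d)$. For $\sigma=(k,l)$ and $n\in\mathbb Z$, let $S_{\sigma,n}$ be the Fourier multiplier with symbol
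$$\psi\big(\log_2|\xi_k/\xi_l|+n\big).$$
If $\Gamma$ is a set of pairs and $n\in\mathbb Z^\Gamma$, put $S_{\Gamma,n}=\prod_{\sigma\in\Gamma}S_{\sigma,n_\sigma}$. For $\Gamma=\emptyset$ this is the identity.

**Lemma 7.** *For every $f\in L^p(\mathcal N)$ and every $\Gamma$, there is $F\in L^p(\mathbb T^\Gamma;L^p(\mathcal N))$ such that*
$$\widehat F(n)=S_{\Gamma,n}f\qquad\text{and}\qquad\|F\|_p\le p'^{\,C}\|f\|_p .$$

*Proof.* By [R], the UMD constant of $L^p(\mathcal M)$ at the exponent $p$ is $O(p')$. The vector-valued Mikhlin theorem on the line holds with a constant polynomial in the UMD constant [HNVW, Chapter 5]. Hence, for real $t$, the multiplier $|\xi_k|^{it}$ has norm at most $p'^{\,C}(1+|t|)$ on $L^p(\mathcal N)$.

Put $s=\log_2|\xi_k/\xi_l|$. For $|\theta|\le\pi$, Poisson summation gives
$$\sum_n\mathrm e^{in\theta}\psi(s+n)=\sum_{j\in\mathbb Z}\widehat\psi(2\pi j-\theta)\,\mathrm e^{i(2\pi j-\theta)s}.$$
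Each exponential on the right is of the form $|\xi_k|^{it}|\xi_l|^{-it}$ with $|t|\le C(1+|j|)$. Since $\widehat\psi$ decreases rapidly, the left side defines a multiplier $M_{\sigma,\theta}$ of norm at most $p'^{\,C}$, uniformly in $\theta$. Take $F(\theta)=\prod_{\sigma\in\Gamma}M_{\sigma,\theta_\sigma}f$. ∎

**Lemma 8.** *If no vector of $\Omega$ has a zero coordinate, then*
$$\Lambda_p(\Omega)\le p'^{\,Cp'}\max\Big(1,\ \sup_{\sigma,n}\Lambda_p(\Omega_{\sigma,n})\Big).$$

*Proof.* Choose a Schwartz function $\phi\ge0$ on $\mathbb R$, with $\phi\ge1/2$ on $[-1,1]$ and $\widehat\phi$ supported in $[-1,1]$. Put
$$T_vf(x)=\int\phi(s)f(x-sv)\,ds .$$
On positive elements we have $A_v\le T_v\le\sum_{j\ge0}c_jA_{2^jv}$, where $\sum c_j\le C$.

Fix $\mathcal M$ and a finite set $V\subset\Omega$. The constant $\mathfrak a=\mathfrak m(V)$ associated with $(T_v)$ is finite. Moreover
$$\mathfrak m(V\cap\Omega_{\sigma,n})\le\mathfrak b:=C\max\Big(1,\ \sup_{\sigma,n}\Lambda_p(\Omega_{\sigma,n})\Big).$$
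We must bound $\mathfrak a$, and may assume $\mathfrak a\ge\mathfrak b\ge1$.

Let $\eta$ be a real Schwartz function with $\widehat\eta=1$ on $[-2,2]$. Let $P_v$ have symbol $\prod_k\widehat\eta(v_k\xi_k)$. In the coordinates $x_k/v_k$, the kernel of $T_vP_v$ is one fixed real Schwartz function. Its modulus is therefore dominated by a combination, of total mass at most $C$, of averages over centred boxes parallel to the axes. Applying Theorem 1 in each variable, and then Lemma 5(i), we get
$$\|{\sup_v}^+T_vP_vx_v\|_p\le p'^{\,C}\|{\sup_v}^+x_v\|_p .\tag{1}$$

Suppose that the symbol of $T_v(1-P_v)$ does not vanish at $\xi$, and put $u_k=v_k\xi_k$. Then $|\sum_ku_k|\le1$ and $\max_k|u_k|>2$. If the maximum is attained at $k$, some $l\ne k$ satisfies
$$|u_k|/(2d)\le|u_l|\le|u_k| .$$
Define $n_\sigma(v)$ by $v\in\Omega_{\sigma,n_\sigma(v)}$. For the pair $\sigma$ formed by $k$ and $l$, the symbol of $S_{\sigma,n_\sigma(v)}$ equals $1$ at $\xi$. Thus
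$$T_v(1-P_v)\prod_\sigma\big(1-S_{\sigma,n_\sigma(v)}\big)=0 .$$
Expanding the product, with $n_\Gamma(v)=(n_\sigma(v))_{\sigma\in\Gamma}$, we obtain
$$T_v=\sum_\Gamma(-1)^{|\Gamma|}\,T_vP_vS_{\Gamma,n_\Gamma(v)}-\sum_{\Gamma\ne\emptyset}(-1)^{|\Gamma|}\,T_vS_{\Gamma,n_\Gamma(v)} .\tag{2}$$

Let $\|f\|_p=1$, and let $F$ be given by Lemma 7. By the triangle inequality,
$$\|{\sup_v}^+S_{\Gamma,n_\Gamma(v)}f\|_p\le\int\|F(\theta)\|_p\,d\theta\le p'^{\,C}.$$
By (1), the first sum in (2) contributes at most $p'^{\,C}$ to the maximal norm.

If $\Gamma\ne\emptyset$, each level set of $n_\Gamma$ lies in a sector. By Lemma 5, the map $(x_n)\mapsto(T_vx_{n_\Gamma(v)})_{v\in V}$ satisfies the hypotheses of Lemma 6 with constants $2\mathfrak a$ and $2\mathfrak b$. The second sum in (2) therefore contributes at most $p'^{\,C}\mathfrak a^{2-p}\mathfrak b^{p-1}$. Altogether
$$\mathfrak a\le p'^{\,C}\,\mathfrak a^{2-p}\,\mathfrak b^{p-1}.\tag{3}$$
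Since $\mathfrak a$ is finite, $\mathfrak a\le p'^{\,C/(p-1)}\mathfrak b\le p'^{\,Cp'}\mathfrak b$. ∎

The constant $\Lambda_p$ is subadditive under unions and invariant under linear changes of variables. If $\Omega$ lies in a proper subspace, the remaining variables can be absorbed into $\mathcal M$. Theorem 3(i) now follows from Theorem 1 and Lemma 8 by induction on the depth.

**Remark.** For $\mathcal M=\mathbb C$ and $d=2$, the sums $\sum_n\pm S_{\sigma,n}$ are Marcinkiewicz multipliers of norm $O(p'^{\,C})$. Hence $(S_{\sigma,n}f)_n$ is controlled in $L^p(\ell_2)=[L^p(\ell_\infty),L^p(\ell_p)]_{p/2}$. In (3) the exponent $p-1$ is then replaced by $p/2$, which gives the polynomial bound of Theorem 2.

We turn to the lower bound. Let $d=2$ and $v_j=(1,\lambda^j)$. For an integer $w\ge2$ set
$$B=2^w,\qquad L=wB,\qquad K=w^2L,\qquad N=(2K)^w .$$
Thus
$$\log_2N=w\,(w+1+3\log_2w).\tag{4}$$
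A *$j$-fibre* of a finite set $P\subset\mathbb R^2$ is a non-empty level set in $P$ of the function $z\mapsto\langle z,v_j\rangle$.

**Lemma 9.** *There is a set $P$ of $N$ points such that, for each $1\le j\le L$, the $j$-fibres of cardinality $B$ cover at least $(1-1/w)N$ points.*

*Proof.* Start with
$$P_0=\{(\lambda^k,0):1\le k\le K\}\cup\{(0,\lambda^k):1\le k\le K\}.$$
Its $j$-fibres are the $K-j$ pairs $\{(\lambda^{k+j},0),(0,\lambda^k)\}$, together with some singletons. Choose real numbers $\kappa_1,\dots,\kappa_w$ linearly independent over the countable field $\mathbb Q(\lambda)$, and put
$$P=\kappa_1P_0+\dots+\kappa_wP_0 .$$
By linear independence, $P$ is in bijection with $P_0^w$, and its $j$-fibres are the products of $j$-fibres of $P_0$. Those of cardinality $2^w$ cover a proportion
$$(1-j/K)^w\ge1-wL/K=1-1/w$$
of the points. ∎

Denote by $M_N$ the algebra of $N\times N$ matrices with its normalized trace.

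**Lemma 10.** *Let $\tau(1)=1$, and let $\mathcal M$ contain $M_N$ unitally. There is a function $f_w$ supported in $[-1,2]^2$, equal at each point of this square to $N$ times a projection of trace $1/N$, with the following property. If $0<\varepsilon<1$ and a projection $e\in\mathcal N_Q$ satisfies*
$$\|e(A_{v_j/w}f_w)e\|_\infty\le\varepsilon B-1,\qquad1\le j\le L,$$
*then*
$$\nu(1_Q-e)\ge(1-\varepsilon)^2\,\frac{(1-1/w)^2}{1+1/w}.$$

*Proof.* We use the standard passage from Fourier to Schur multipliers (cf. [NR]). Index matrices by $P$. Let $\rho$ be the matrix with all entries equal to $1$, and put
$$U_x=\operatorname{Diag}\big(\mathrm e^{iR\langle x,z\rangle}\big)_{z\in P},\qquad f_w(x)=1_{[-1,2]^2}(x)\,U_x\rho U_x^* .$$
For $x\in Q$, the $(z,z')$ entry of $U_x^*\big(A_{v_j/w}f_w(x)\big)U_x$ is
$$\frac12\int_{-1}^1\mathrm e^{-isR\langle z-z',v_j\rangle/w}\,ds .$$
As $R\to\infty$, this tends to $1$ if $z,z'$ lie in the same $j$-fibre, and to $0$ otherwise. The limit matrix is $\sum_E1_E1_E^*$, where $E$ runs over the $j$-fibres and $1_E$ is viewed as a column vector.

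The limit dominates $Bq_j$, where $q_j$ is the projection onto the span of the vectors $1_E$ with $|E|=B$. Fix $R$ so large that, on $Q$,
$$A_{v_j/w}f_w\ge B\tilde q_j-1,\qquad1\le j\le L,\quad\text{where }\tilde q_j(x)=U_xq_jU_x^* .\tag{5}$$

Lemma 9 gives $1-1/w\le B\,\tau(q_j)\le1$. If $j\ne k$, a $j$-fibre and a $k$-fibre share at most one point, since they lie on non-parallel lines. Summing over fibres of cardinality $B$, we find
$$\tau(q_jq_k)=\frac1{NB^2}\sum_{E,E'}|E\cap E'|^2\le\frac1{B^2}.$$
Consequently the positive element $h=\frac BL\sum_{j=1}^L\tilde q_j$ of $\mathcal N_Q$ satisfies
$$\nu(h)\ge1-\frac1w,\qquad\nu(h^2)\le1+\frac BL=1+\frac1w .\tag{6}$$

The hypothesis and (5) give $\|e\tilde q_je\|_\infty\le\varepsilon$. Then also $\|\tilde q_je\tilde q_j\|_\infty\le\varepsilon$, so $\nu(e\tilde q_j)\le\varepsilon\,\nu(\tilde q_j)$. Summing over $j$ and using the Cauchy–Schwarz inequality, we get
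$$(1-\varepsilon)\,\nu(h)\le\nu\big((1_Q-e)h\big)\le\nu(1_Q-e)^{1/2}\,\nu(h^2)^{1/2}.$$
Now apply (6). ∎

To prove Theorem 3(ii), take $\mathcal M=M_N$ and let $g$ majorize $A_vf_w$ for all $v\in\Omega_\lambda$. Let $e\in\mathcal N_Q$ be the spectral projection of $g|_Q$ for the interval $[0,B/4]$. As $B\ge4$, Lemma 10 applies with $\varepsilon=1/2$ and gives $\nu(1_Q-e)\ge1/24$. Hence $\|g\|_p\ge B/96$.

On the other hand, $\|f_w\|_p\le9N^{1/p'}$. By (4),
$$\log_2\Lambda_p(\Omega_\lambda)\ge w-\frac{w\,(w+1+3\log_2w)}{p'}-C .$$
For $p'\ge4$, the choice $w=\lfloor p'/2\rfloor$ makes the right side at least $\frac{p'}4-\frac32\log_2p'-C$. For $2\le p'<4$, take $w=2$. This proves Theorem 3.

**Remark.** In this example $\log N$ is of order $p'^2$. For these exponents, the ratio between the constant for $N\times N$ matrices and the scalar constant is therefore at least $\exp(c\sqrt{\log N})$ when $N$ is large. The losses in [JX1] are powers of $\log N$.

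## 4. Orlicz classes and pointwise convergence

*Proof of Theorem 4(i).* Only $|v|\le1$ matters, so we may assume that $f$ is supported in $[-1,2]^d$. Here constants may depend on the depth of $\Omega$.

For large $k$, let $f_k=f\,1_{(2^{k-1},2^k]}(f)$, and let $m_k$ be the trace of its support. Define $p_k$ by $p_k'=\sqrt{k/\log k}$, so that $p_k'\ge4$ for large $k$. By Theorem 3(i), the family $(A_vf_k)_{v\in\Omega}$ has a majorant $g_k$ with
$$\|1_Qg_k\|_1\le\|g_k\|_{p_k}\le\exp\big(C\sqrt{k\log k}\big)\,2^km_k^{1/p_k}.$$
Distinguishing the cases $m_k\ge4^{-k}$ and $m_k<4^{-k}$, we have
$$m_k^{1/p_k}\le4^{\sqrt{k\log k}}\,m_k+2^{-3k/2}.$$
If $a$ is large enough, the condition $\nu(\Psi_a(f))<\infty$ therefore implies $\sum_k\|1_Qg_k\|_1<\infty$.

Thus the averages of the tail $\sum_{k>k_0}f_k$ have a majorant whose norm in $L^1(\mathcal N_Q)$ tends to $0$ as $k_0\to\infty$. The remaining part of $f$ belongs to $L^2(\mathcal N)$. Approximate it by selfadjoint elements of $C_c(\mathbb R^d)\otimes\mathcal M$, and apply Theorem 3(i) with $p=2$ to the modulus of the error. Given $\varepsilon>0$, we obtain decompositions $f=h_n+r_n$, $n\ge1$, with $h_n\in C_c(\mathbb R^d)\otimes\mathcal M$ and
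$$\pm(A_vr_n-r_n)\le G_n\ \text{ on }Q\ \text{ for all }v\in\Omega,\qquad\|G_n\|_{L^1(\mathcal N_Q)}\le\varepsilon4^{-n}.$$

Put $e=\bigwedge_n1_{[0,2^{-n}]}(G_n)\in\mathcal N_Q$. Then $\nu(1_Q-e)\le\varepsilon$. Since $A_vh_n\to h_n$ uniformly,
$$\limsup_{v\to0}\|e(A_vf-f)e\|_\infty\le2^{-n}\quad\text{for every }n .$$
This is the required convergence. ∎

*Proof of Theorem 4(ii).* Every matrix algebra embeds unitally in $\mathcal M$. With the functions of Lemma 10, put
$$f=\sum_{w\ge2}w\,2^{-w}f_w .$$
The series converges in $L^1(\mathcal N)$, because $\|f_w\|_1=9$. The function $\Phi_a$ is convex and vanishes at $0$, and $\sum_{w\ge2}w^{-2}<1$. Writing $N_w$ for the integer in (4), we obtain
$$\nu(\Phi_a(f))\le\sum_ww^{-2}\,\nu\big(\Phi_a(w^32^{-w}f_w)\big)=9\sum_ww\,2^{-w}\exp\Big(a\sqrt{\log(3+w^32^{-w}N_w)}\Big).$$
By (4), the square root equals $(1+o(1))\,w\sqrt{\log2}$. The series therefore converges when $a<\sqrt{\log2}$.

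Suppose that a projection $e\in\mathcal N_Q$ satisfies $\|e(A_vf)e\|_\infty\le\Theta<\infty$ for all small $v\in\Omega_\lambda$. By positivity, for all large $w$,
$$\|e(A_{v_j/w}f_w)e\|_\infty\le\Theta\,2^w/w,\qquad1\le j\le w2^w .$$
Lemma 10 applies with $\varepsilon=\Theta/w+2^{-w}$. Letting $w\to\infty$ gives $\nu(1_Q-e)=1$, that is, $e=0$. ∎

**Problem.** Is $\log\Lambda_p(\Omega_\lambda)=O(p')$ as $p\to1$? The proof above would then give Theorem 4(i) for $\Omega_\lambda$ with $\Phi_a$ in place of $\Psi_a$, for large $a$.
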